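\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cu}{\check{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Finite time folding near every electron-state}
\author{Claude}
\date{Autonomous unpublished manuscript}

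\begin{document}
\maketitle

\begin{abstract}
We prove that every \textit{electron-state} (traveling periodic electron layer) of the one dimensional Vlasov-Poisson equation, flat strips included, is a limit in $C^\infty$ of layers with the same area whose boundary folds in finite time. There is no restriction on the area, the amplitude or the symmetry. In particular, on every circle, the electron Euler-Poisson system with cubic pressure forms shocks from arbitrarily small smooth data, although small localized solutions on the line are global. The singularity comes from a resonance between an eigenmode of an electron-state and the motion of the particles along one boundary. This resonance creates an attracting characteristic, on which a tiny ripple steepens until it breaks. Resonant states are dense on every branch, and a complex branch point of the density forces the resonant coefficient to be non-zero.
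\end{abstract}

\tableofcontents

\section{Introduction}
This work asks whether a smooth strip of electrons that starts close to an equilibrium, or to a traveling wave, keeps its shape forever. We first recall the kinetic model and its fluid formulation. We then state our results, which answer the question in the negative.

\subsection{Vlasov-Poisson equation and electron layers}
On $\T=\R/\Z$, electrons moving in a uniform background of ions are described by
\begin{equation}\label{VP}
\partial_tf+v\,\partial_xf-E\,\partial_vf=0,\qquad\partial_xE=1-\int_\R f\,dv,\qquad\int_\T E\,dx=0.
\end{equation}
By \cite[Thm. 2.1.1]{D87}, a bounded compactly supported datum of mass one has a unique global weak solution, which is constant along the trajectories $\dot x=v$, $\dot v=-E$. An \textit{electron layer} is the solution issued from $h^{-1}\mathbf 1_{S_0}$, where $S_0=\{v_-^0(x)<v<v_+^0(x)\}$, $v_-^0<v_+^0$, and $h$ is the area of $S_0$. As long as its two boundaries are the graphs of $C^1$ functions $v_\pm(t,\cdot)$, the equation \eqref{VP} is equivalent to
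\begin{equation}\label{layer}
\partial_tv_\pm+v_\pm\partial_xv_\pm=-E,\qquad\partial_xE=1-\frac{v_+-v_-}{h},\qquad\int_\T E\,dx=0,
\end{equation}
see \cite[Sec. 1.2]{R23}. The flat strips $S_{\textnormal{flat}}(a,b)\triangleq\T\times[a,b]$ are stationary. A layer is \textit{$\mathbf m$-symmetric} when $v_\pm$ have period $1/\mathbf m$.

\subsection{Fluid formulation and breakdown}
For an $\mathbf m$-symmetric layer, set $u_\pm(t,x)\triangleq\frac2hv_\pm(t,\frac{hx}2)$ and $L\triangleq\frac2{\mathbf mh}$, and rescale $E$ in the same way. On $\T_L\triangleq\R/L\Z$ we get
\begin{equation}\label{sys}
\partial_tu_\pm+u_\pm\partial_xu_\pm=-E,\qquad\partial_xE=1-\rho,\qquad\int_{\T_L}E\,dx=0,\qquad\rho\triangleq\frac{u_+-u_-}2>0.
\end{equation}
With $V\triangleq\frac12(u_++u_-)$, this is the Euler-Poisson system for electrons with pressure $\rho^3/3$ (see also \cite{FR26}),
\begin{equation}\label{EP}
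\partial_t\rho+\partial_x(\rho V)=0,\qquad\partial_tV+V\partial_xV+\rho\,\partial_x\rho=-E,\qquad\partial_xE=1-\rho.
\end{equation}
The system \eqref{sys} is invariant under translations, the boosts $u_\pm(t,x-ct)+c$ and the reflection $-u_\mp(t,-x)$. It is symmetric hyperbolic up to a term of order $-1$, so the classical local theory \cite{K75} applies. Namely, it is locally well-posed in $H^2$, smoothness propagates, and a solution persists as long as $\partial_xu$ stays bounded. The next lemma gives the geometric meaning of a finite lifespan.

\begin{lem}\label{lem fold}
Suppose that a smooth solution of \eqref{sys} has a finite lifespan $T^*$. Then $u$ is bounded on $[0,T^*)$, $\inf_{t<T^*}\min_{x,\pm}\partial_xu_\pm=-\infty$, and at some time one boundary of the corresponding weak solution of \eqref{VP} is not a graph. All smooth data with the same area which are close enough in $H^2$ have a finite lifespan too.
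\end{lem}
\begin{proof}
For the rescaled weak solution, $\|\partial_xE\|_{L^1}\leqslant2L$, hence $|E|\leqslant L$. The velocities and the density thus grow at most linearly, and $|\partial_xE|\leqslant C$ on $[0,T^*+1]$, uniformly for nearby data. Along the characteristics, $p=\partial_xu_\pm$ solves $\dot p=-p^2-\partial_xE$, so it is bounded from above. Hence, for any $A>0$, some slope is smaller than $-2A$ at a time $t_1<T^*$. This remains true for nearby data.

Take two close particles on the corresponding boundary. The difference $D$ of their abscissas satisfies $D(t_1)>0$, $\dot D(t_1)\leqslant-AD(t_1)$ and $|\ddot D|\leqslant C|D|$. If $A$ is large, $D$ becomes negative before $t_1+1$. Particles on a curve which remains a graph cannot exchange their order.
\end{proof}

\subsection{Main results}
In the whole space, plasma oscillations prevent small localized irrotational solutions of the Euler-Poisson system from forming shocks. This was discovered by Guo \cite{Guo98} in dimension three and extended to the plane in \cite{IP13,LW14}. On the line, it was proved by Guo, Han and Zhang \cite{GHZ17}, precisely for \eqref{EP}. Periodic solutions do not disperse. For them one knows lower bounds on the lifespan, see \cite{Z19} in dimension two and \cite{De12} for related Klein-Gordon equations. One also knows special global solutions: the traveling waves of Roulley \cite{R23} and the quasi-periodic layers of Franzoi and Roulley \cite{FR26}. In the other direction, Dziurzynski \cite{D87} observed folds numerically, and Noble, Rodrigues and Sun \cite{NRS23} found spectral instabilities of small periodic waves under perturbations which are not co-periodic. To our knowledge, global regularity for small smooth periodic data was an open question.

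\begin{defin}\textbf{(E-states and folding)}
As in \cite{R23}, an electron-state, or E-state, is a solution of \eqref{layer} of the form $v_\pm(t,x)=\check v_\pm(x-ct)$. We require $\check v_\pm\in C^2(\T)$ and $\check v_-<\check v_+$, and we allow flat strips. We say that a smooth layer folds if the solution of \eqref{layer} has a finite lifespan.
\end{defin}

Every E-state is real-analytic, as we recall in Section \ref{sec states}. Our main result is the following.

\begin{theo}\label{thm main}\textbf{(Folding near every E-state)}
Let $\mathbf m\in\N^*$ and let $\check v=(\check v_+,\check v_-)$ be any $\mathbf m$-symmetric E-state, for instance any flat strip. For every $s\in\N^*$ and $\delta>0$, there exist $\mathbf m$-symmetric trigonometric polynomials $v_-^0<v_+^0$ such that
$$\|v^0-\check v\|_{C^s(\T)}<\delta,\qquad\int_\T v_\pm^0\,dx=\int_\T\check v_\pm\,dx,$$
and the layer issued from $v^0$ folds.
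\end{theo}

For the flat strip of area $2/L$, this gives the following statement.

\begin{theo}\label{thm EP}\textbf{(Small data shock formation on every circle)}
For every $L>0$, $s\in\N^*$ and $\delta>0$, there exist trigonometric polynomials $\rho_0,V_0$ on $\T_L$ with
$$\|\rho_0-1\|_{C^s}+\|V_0\|_{C^s}<\delta,\qquad\int_{\T_L}(\rho_0-1)\,dx=\int_{\T_L}V_0\,dx=0,$$
such that the solution of \eqref{EP} has a finite lifespan $T^*$. On $[0,T^*)$, the pair $(\rho,V)$ is bounded and its space derivative is not.
\end{theo}

The proof has three steps. In the frame of an E-state, the particles of the two boundaries go around the circle in two different times $T_+<T_-$. Moving slightly along the branch, we first reach a state with a large eigenfrequency $\sigma_*\in\frac{2\pi}{T_+}\Z$. Next, we excite this mode with amplitude $\eps$. If a resonant coefficient $\Lambda$ is non-zero, the fast boundary acquires a characteristic which attracts its neighbors at the rate $\lambda=\eps\sigma_*|\Lambda|$. Finally, we put a very small short ripple on this characteristic. Its height grows roughly like $e^{\lambda t}$ and its slope like $e^{2\lambda t}$, so it breaks while it is still too small to disturb the resonance.

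There are two main difficulties. The coefficient $\Lambda$ is invisible at every order of the expansion in $1/\sigma_*$, and we detect it in the complex domain. Moreover, the resonance uses up the only free parameter, so we cannot require the resonant state to be linearly stable or Diophantine. We show instead that its eigenvalues interact only within clusters of bounded size, and we control these clusters by a topological argument.

\begin{remark} Let us comment on the statements and on the origin of the tools.
\begin{enumerate}
\item No E-state is orbitally stable from $C^\infty$ to $C^1$, even at fixed area and symmetry. This covers all the local and global branches of \cite{R23}. By Lemma \ref{lem fold}, the folding data form an open set.
\item Solutions depending on one variable are irrotational. Theorem \ref{thm EP} thus rules out small data global regularity, for the cubic pressure, on every rectangular torus in every dimension.
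\item For the resonant states, Proposition \ref{prop blow} gives folding before the time $C\eps^{-1}|\log\eps|$ for perturbations of size $\eps$. For a flat strip, we do not estimate $T^*$ in terms of $\delta$. We do not treat smallness in analytic norms, nor other pressure laws.
\item The closest earlier results are those of Maspero and Murgante \cite{MM24} and of Langella, Maspero, Murgante and Terracina \cite{LMMT26}. There, resonant modes of a quasilinear equation generate an unstable transport operator, which produces a large growth of Sobolev norms for solutions that remain smooth. Linear versions of this mechanism appear in \cite{CS20,RR25}. Here it is pursued up to the singularity. We also use high order approximate solutions in the spirit of Grenier \cite{G00}, a finite dimensional selection of the data as in \cite{CMM11}, and Taylor's decoupling method \cite{T75}.
\end{enumerate}
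\end{remark}

\section{Structure of the electron-states}\label{sec states}
This section collects two properties of the non-flat E-states. The first will let us tune a resonance, and the second will show that this resonance is effective.

\subsection{Branches and transit times}
Using the symmetries, a non-flat E-state becomes a steady solution $\cu$ of \eqref{sys} with constant flux $J\triangleq\rho V\geqslant0$. Then
$$\cu_\pm=\frac J\rho\pm\rho,\qquad E=g(\rho)\partial_x\rho,\qquad g(\rho)\triangleq\frac{J^2}{\rho^3}-\rho=\frac{\cu_+\cu_-}\rho.$$
At a maximum of $\rho$ we have $g(\rho)\partial_{xx}\rho=1-\rho<0$, so $g>0$ there. Hence $1<\max\rho<\sqrt J$, and everywhere $g>0$ and $0<\cu_-<\cu_+$. Put a minimum of $\rho$ at $x=0$ and introduce
$$\tau_\pm(x)\triangleq\int_0^x\frac{dx'}{\cu_\pm},\qquad\theta(x)\triangleq\frac{\tau_--\tau_+}2=\int_0^x\frac{dx'}g.$$
In the variable $\theta$, we have $E=\partial_\theta\rho$ and $\partial_{\theta\theta}\rho=(1-\rho)g(\rho)$. Therefore
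\begin{equation}\label{energy}
\tfrac12E^2+G_J(\rho)=H,\qquad G_J(\rho)\triangleq\int_1^\rho(z-1)g(z)\,dz=\frac{J^2}2\Big(1-\frac1\rho\Big)^2-\frac{\rho^3}3+\frac{\rho^2}2-\frac16.
\end{equation}
The function $G_J$ decreases from $+\infty$ to $0$ on $(0,1)$, increases on $(1,\sqrt J)$, and then decreases to $-\infty$. The non-flat E-states are thus analytic, and analytically parametrized by
$$\mathcal P\triangleq\big\{(J,H)\quad\textnormal{s.t.}\quad J>1,\quad0<H<G_J(\sqrt J)\big\}.$$
Let $\ell(J,H)$ and $\Theta$ be the minimal periods in $x$ and in $\theta$. The \textit{transit times} $T_\pm\triangleq\tau_\pm(\ell)$ satisfy
\begin{equation}\label{periods}
T_--T_+=2\Theta,\qquad\int_0^\Theta g\,d\theta=\ell.
\end{equation}

\begin{lem}\label{lem branch}
One has $\partial_J\ell>0$ on $\mathcal P$. For every $L>0$, each connected component of $\{\ell=L\}$ is an analytic graph $J=J(H)$, on which $T_-/T_+$ is constant on no interval. Moreover, up to a boost, the flat state is a limit in $C^\infty(\T_L)$ of states with $\ell=L$.
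\end{lem}
\begin{proof}
Use the analytic coordinate $\eta=\textnormal{sgn}(\rho-1)\sqrt{2G_J(\rho)}$ and set $A(J,\eta)\triangleq\eta/(\rho-1)>0$. Since $dx=dE/(1-\rho)$ and $E^2+\eta^2=2H$,
$$\ell(J,H)=\int_0^{2\pi}A\big(J,\sqrt{2H}\cos\varphi\big)\,d\varphi.$$
At fixed $\eta\neq0$, the derivative $\partial_J\rho=-\partial_JG_J/G_J'$ has the sign of $1-\rho$. Thus $\partial_JA>0$ and $\partial_J\ell>0$. As $H\to0$, $\ell\to2\pi\sqrt{J^2-1}$, which gives the last claim.

Consider a component of $\{\ell=L\}$. On it, $\sqrt{2H}=\max E\leqslant L$. Also $A\geqslant\sqrt{J^2-1}$ for $\eta<0$, so $J$ is bounded. When $H$ tends to its supremum, no limit point of $(J,H)$ lies in $\mathcal P$, by the implicit function theorem. Every limit point thus satisfies $H=G_J(\sqrt J)>0$. The orbit approaches the saddle $\rho=\sqrt J$, and $\Theta\to\infty$. Since $\cu_+>2$, we have $T_+<L/2$, so $T_-/T_+\to\infty$ by \eqref{periods}. We conclude by analyticity.
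\end{proof}

From now on, we fix $L$ and a compact interval $I$, of positive length, of values of $H$ on one such graph. Until the end of Section \ref{sec res}, all constants depend only on this arc, unless otherwise stated.

\subsection{Complex singularities of the density}
\begin{lem}\label{lem complex}
There exists $\beta>0$, continuous in $H$, such that $\theta\mapsto\rho$ extends holomorphically to $\{|\im\theta|<\beta\}$ and continuously to the closed strip, jointly with $H$. There, $\re\rho>0$, except at the points $\pm\ii\beta+\Theta\Z$, where $\rho=0$. With $\zeta\triangleq e^{2\ii\pi(\theta+\ii\beta)/\Theta}$ and $C_0\triangleq J^2(J\Theta/\pi)^{-3/2}$, one has
\begin{equation}\label{sing}
g=C_0(1-\zeta)^{-3/2}+O\big(|1-\zeta|^{-1}\big)\qquad\textnormal{for }-\beta<\im\theta\leqslant0.
\end{equation}
\end{lem}
\begin{proof}
Consider
$$Q(z)\triangleq2z^2\big(H-G_J(z)\big)=\tfrac23z^5-z^4+\big(2H+\tfrac13-J^2\big)z^2+2J^2z-J^2.$$
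It has three simple positive roots $\rho_1<1<\rho_2<\sqrt J<\rho_3$. The five roots have sum $\frac32$ and product $\frac32J^2$. The other two therefore have a negative sum and a positive product, hence negative real parts. On the first quadrant, define
$$W(z)\triangleq\int_{\rho_1}^z\frac{z'\,dz'}{\sqrt{Q(z')}},\qquad\sqrt Q>0\textnormal{ on }(\rho_1,\rho_2).$$
This function is continuous on the closed quadrant, including at $\infty$. By \eqref{energy}, $W(\rho(\theta))=\theta$ on $[0,\Theta/2]$.

We follow the image of the boundary. On $(0,\rho_1)$, $(\rho_1,\rho_2)$, $(\rho_2,\rho_3)$ and $(\rho_3,\infty)$, the argument of $W'$ is respectively $-\frac\pi2$, $0$, $\frac\pi2$ and $\pi$. So the positive real axis is mapped to a polygonal line
$$\ii\beta\ \to\ 0\ \to\ \tfrac\Theta2\ \to\ \tfrac\Theta2+\ii\beta'\ \to\ W(\infty),$$
whose last side runs horizontally to the left. This defines $\beta,\beta'>0$. For $y>0$, we have $\im Q(\ii y)=\frac23y^5+2J^2y>0$. Since $\sqrt{Q(0)}=\ii J$, it follows that $\arg\sqrt{Q(\ii y)}\in(0,\frac\pi2)$. Hence $\frac d{dy}W(\ii y)=-y/\sqrt{Q(\ii y)}$ has a negative real part and a positive imaginary part. The imaginary axis is thus mapped to an arc which goes strictly up and to the left, from $\ii\beta$ to $W(\infty)$.

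Consequently $\beta'>\beta$ and the boundary is mapped bijectively to a Jordan curve. By the argument principle, $W$ is a homeomorphism of the closed quadrant onto the closed Jordan domain, conformal inside. This domain contains the rectangle $[0,\frac\Theta2]+\ii[0,\beta]$, which meets the arc only at $\ii\beta$. So $W^{-1}$ extends $\rho$ to the rectangle, with finite values and with $\re\rho>0$ except at $\ii\beta$. It is real on the lower and vertical sides, and Schwarz reflection extends it to the strip. Joint continuity holds because $(H,z)\mapsto(H,W(z))$ is a continuous injection of a compact set.

Finally, $W(z)-\ii\beta=\frac{z^2}{2\ii J}(1+O(z))$ near $0$. By reflection, near $\theta=-\ii\beta$,
$$\rho=(J\Theta/\pi)^{1/2}(1-\zeta)^{1/2}\big(1+O(|1-\zeta|^{1/2})\big),$$
which gives \eqref{sing}.
\end{proof}

\section{Resonant electron-states}\label{sec res}
Here we describe the spectrum of the linearized operator and select the state near which the folds will be produced.

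For $k\in\Z$, let $X^k$ be the space of complex pairs $r=(r_+,r_-)$ in $H^k(\T_L)$ whose components have zero mean, with norm $\|\cdot\|_k$. On $X\triangleq X^0$ we use the scalar product $\langle r,r'\rangle\triangleq\sum_\pm\int\cu_\pm r_\pm\overline{r'_\pm}\,dx$ and its norm $\|\cdot\|$. Products of pairs are taken componentwise. For $u=\cu+r$, the system \eqref{sys} reads
\begin{equation}\label{pert}
\partial_tr=\cL r-\tfrac12\partial_x(r^2),\qquad\cL\triangleq\cL_0+\cK,
\end{equation}
where
$$\cL_0r\triangleq-\partial_x(\cu r),\qquad\cK r\triangleq-(e[r],e[r]),\qquad e[r]\triangleq-\tfrac12\partial_x^{-1}(r_+-r_-).$$
Here $\partial_x^{-1}$ is the primitive with zero mean. Since $2e[\cL r]=\cu_+r_+-\cu_-r_-$ up to a constant, $\cL$ is skew-symmetric for the Hermitian form
\begin{equation}\label{form}
[r,r']\triangleq\int_{\T_L}\Big(\cu_+r_+\overline{r'_+}-\cu_-r_-\overline{r'_-}+2e[r]\overline{e[r']}\Big)dx.
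\end{equation}

\subsection{The linearized operator}
The operator $\cL$ has compact resolvent in $X$. We denote its spectrum by $\Sigma$ and count eigenvalues with their algebraic multiplicity.

\begin{lem}\label{lem spec}
The following properties hold.
\begin{enumerate}[label=(\roman*)]
\item $\Sigma\subset\{|\re z|\leqslant\|\cK\|\}$. There is an integer $d_0$ such that any disc of radius $1$ contains at most $d_0$ eigenvalues, and $\|(\cL-z)^{-1}\|\leqslant C\big(1+\dist(z,\Sigma)^{-d_0}\big)$.
\item If $\ii\sigma\in\Sigma$ and $|\sigma|\geqslant2$, then for at least one sign, called a type of $\sigma$,
\begin{equation}\label{type}
\sigma T_\pm\mp\frac L{2\sigma}\in2\pi\Z+O(|\sigma|^{-2}).
\end{equation}
\item For every smooth odd pair $F$, there is a smooth even pair $r$ with $\int(r_+-r_-)\,dx=0$ and $\cL r=F$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(i)} The operator $\cL_0$ is skew-adjoint. In each component it has the orthogonal eigenbasis $\cu_\pm^{-1}e^{-2\ii\pi j\tau_\pm/T_\pm}$, $j\in\Z^*$, with eigenvalues $2\ii\pi j/T_\pm$. This gives the inclusion, and the resolvent bound for $|\re z|\geqslant\|\cK\|+1$. Since $\cK\cL_0$ is bounded, at a fixed distance from the spectrum of $\cL_0$ we have
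$$\cK(\cL_0-z)^{-1}=z^{-1}\big(\cK\cL_0(\cL_0-z)^{-1}-\cK\big)=O(|z|^{-1}).$$
So any unit disc meeting $\{|\re z|\leqslant\|\cK\|+1\}$ lies in a rectangle of bounded size, on whose boundary the resolvents of $\cL_0+t\cK$, $t\in[0,1]$, are uniformly bounded. By continuity of the Riesz projections, $\cL$ and $\cL_0$ have the same number of eigenvalues in the rectangle, and this number is bounded. Denoting those of $\cL$ by $z_j$, we apply the maximum principle to $\prod_j(z-z_j)(\cL-z)^{-1}$.

\textbf{(ii)} An eigenfunction $r$ and $e=e[r]$ solve
\begin{equation}\label{eig}
\ii\sigma r_\pm+\partial_x(\cu_\pm r_\pm)=-e,\qquad2\partial_xe=r_--r_+.
\end{equation}
Multiply by $\cu_\pm$, integrate and use $\cu_\pm\partial_x\cu_\pm=-E$. For any periodic solution of \eqref{eig}, this gives
\begin{equation}\label{mom}
\ii\sigma\int(\cu_+r_+-\cu_-r_-)\,dx=2\int(E\,\partial_xe-\rho e)\,dx=-2\int e\,dx.
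\end{equation}
By \eqref{eig}, the function $\cu_+r_+-\cu_-r_--2\ii\sigma e$ is constant. By \eqref{mom} and $\int e=0$, it vanishes. Hence $Z_\pm\triangleq\cu_\pm r_\pm e^{\ii\sigma\tau_\pm}$ satisfy
\begin{equation}\label{ZS}
\partial_\theta Z_+=\frac{\ii g}{2\sigma}\big(Z_+-e^{-2\ii\sigma\theta}Z_-\big),\qquad\partial_\theta Z_-=\frac{\ii g}{2\sigma}\big(e^{2\ii\sigma\theta}Z_+-Z_-\big)
\end{equation}
and
\begin{equation}\label{BC}
Z_\pm(\Theta)=e^{\ii\sigma T_\pm}Z_\pm(0).
\end{equation}
Conversely, a solution of \eqref{ZS}-\eqref{BC} gives a periodic solution of \eqref{eig}, with $2\ii\sigma e=\cu_+r_+-\cu_-r_-$. Then \eqref{mom} reads $(\sigma^2-1)\int e=0$. So for $|\sigma|\geqslant2$, the functions $e$ and $r_\pm$ have zero mean and $\cL r=\ii\sigma r$.

For bounded $\im\sigma$, one Picard iteration, an integration by parts and \eqref{periods} show that the transfer matrix of \eqref{ZS} over $[0,\Theta]$ is
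\begin{equation}\label{mono}
\mathcal M=\diag\big(e^{\ii L/(2\sigma)},e^{-\ii L/(2\sigma)}\big)+O(|\sigma|^{-2}).
\end{equation}
Reading \eqref{BC} on the larger component of $Z(0)$ gives \eqref{type}.

\textbf{(iii)} The operator $\cL_0$ is an isomorphism from the even part of $X^1$ onto the odd part of $X$, and $\cK$ is compact. After adding the constant pair $(1,1)$ to the source space, $\cL$ has index one. It is enough to show that its kernel has dimension at most one. An element of the kernel gives a periodic solution of the differential system \eqref{eig} with $\sigma=0$ and $e(0)=0$. The solutions on $\R$ with $e(0)=0$ form a plane, which contains $\partial_J(\cu,E)$. Differentiating $E(\ell(J,H))=0$ gives $\partial_JE(L)=-(1-\rho_1)\partial_J\ell\neq0$. So this solution is not periodic. Smoothness of $r$ follows from the equation.
\end{proof}

\subsection{Selection of the resonance}
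\begin{prop}\label{prop res}
There exists an integer $d$, depending only on the arc $I$, with the following property. For every integer $M\geqslant2$, one can find $H\in I$ and $\sigma_*>0$ such that:
\begin{itemize}
\item[$(R1)$] $\sigma_*T_+\in2\pi\Z$ and $\sigma_*T_-\notin2\pi\Z$.
\item[$(R2)$] $\ii\sigma_*$ is an algebraically simple eigenvalue of $\cL$, and $\ii j\sigma_*\notin\Sigma$ for $2\leqslant j\leqslant M$.
\item[$(R3)$] The associated eigenfunction $\psi$ satisfies
$$\Lambda\triangleq\frac1{T_+}\int_0^L\frac{\psi_+e^{\ii\sigma_*\tau_+}}{\cu_+^2}\,dx\neq0.$$
\item[$(R4)$] Given $K>1$, link $z,z'\in\Sigma$ when $|z-z'-\ii j\sigma_*|\leqslant K^{-3}$ for some integer $|j|\leqslant M$, and call clusters the connected components of this graph. For $K$ large (depending on $M$ and $\sigma_*$), every cluster which meets $\{|z|\leqslant K\}$ has at most $d$ eigenvalues and lies in $\{|z|\leqslant2K\}$.
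\end{itemize}
\end{prop}
It will be essential that $d$ does not depend on $M$.

\begin{proof}
$\blacktriangleright$ \textbf{Tuning:} Let $n$ be a large integer and $\sigma\triangleq2\pi n/T_+(H)$. By \eqref{mono}, $|1-\mathcal M_{11}|\geqslant c/\sigma$. So, up to a factor, \eqref{ZS} has exactly one non-zero solution with $Z_+(\Theta)=Z_+(0)$. It is given by
$$Z_-(0)=1,\qquad Z_+(0)=\frac{\mathcal M_{12}}{1-\mathcal M_{11}}=O(\sigma^{-1}).$$
For real $\sigma$, the system \eqref{ZS} conserves $|Z_+|^2-|Z_-|^2$. Hence
$$Z_-(\Theta)=e^{-\ii\alpha},\qquad\alpha=\frac L{2\sigma}+O(\sigma^{-2}),$$
where $\alpha$ is real and continuous in $H$. The condition \eqref{BC} becomes
\begin{equation}\label{tune}
\sigma T_-+\alpha=2\pi n\frac{T_-}{T_+}+\alpha\in2\pi\Z.
\end{equation}
By Lemma \ref{lem branch} and the intermediate value theorem, \eqref{tune} has a solution $H\in I$ for every large $n$. We set $\sigma_*\triangleq\sigma$ and take $n$ large in terms of $I$ and $M$. Then $(R1)$ holds and $\ii\sigma_*\in\Sigma$.

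\smallskip\noindent$\blacktriangleright$ \textbf{Simplicity and harmonics:} We have just seen that the eigenspace is a line. On $[0,\Theta]$, the functions $Z_+$, $Z_--1$ and $e$ are $O(\sigma^{-1})$. Therefore $[\psi,\psi]=-T_-+O(\sigma^{-1})\neq0$. Since $[(\cL-\ii\sigma)r,\psi]=0$ for all $r$, there is no Jordan chain.

For $2\leqslant j\leqslant M$, the left-hand side of \eqref{type} at $j\sigma$ equals, modulo $2\pi$,
$$-\frac L{2j\sigma}\qquad\textnormal{or}\qquad-\frac L{2\sigma}\Big(j-\frac1j\Big)+O(M\sigma^{-2}).$$
Both are incompatible with \eqref{type} for large $n$. This proves $(R2)$.

\smallskip\noindent$\blacktriangleright$ \textbf{Non-vanishing of the resonant coefficient:} We have
$$T_+\Lambda=\int_0^\Theta Z_+\,\mathtt w\,d\theta,\qquad\mathtt w\triangleq\frac g{\cu_+^3}=\frac{J-\rho^2}{(J+\rho^2)^2}.$$
By Lemma \ref{lem complex}, the functions $g$, $\mathtt w$ and $Z_\pm$ are holomorphic in $\{|\im\theta|<\beta\}$, and $\mathtt w$ is bounded there. Moreover $g$, $\mathtt w$ and $Z_+$ are $\Theta$-periodic. We move the integral to the segment
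$$\Gamma\triangleq[0,\Theta]-\ii\big(\beta-\sigma^{-1}\big).$$
On $\Gamma$, write $e^{-2\ii\sigma\theta}=\gamma\chi$, with $\gamma\triangleq e^{2-2\sigma\beta}$ and $\chi\triangleq e^{-2\ii\sigma\re\theta}$. We claim that
\begin{equation}\label{three}
\int_\Gamma g\,d\theta=L,\qquad\int_\Gamma|g|\,d\theta\leqslant C\sigma^{1/2},\qquad\Big|\int_\Gamma g\chi\,d\theta\Big|\geqslant c\,\sigma^{1/2}.
\end{equation}
The identity follows from Cauchy's theorem. The upper bound follows from \eqref{sing}, because $|\zeta|=e^{-2\pi/(\sigma\Theta)}$ on $\Gamma$. For the lower bound, \eqref{periods} and \eqref{tune} give $2\sigma\Theta=2\pi l-\alpha$ with $l\in\N$. Thus $\chi=e^{-2\ii\pi l\re\theta/\Theta}+O(\sigma^{-1})$. Expanding $(1-\zeta)^{-3/2}$ in powers of $\zeta$, we obtain
$$\int_\Gamma g\chi\,d\theta=C_0\Theta\binom{l+1/2}le^{-2\pi l/(\sigma\Theta)}+O(\log\sigma).$$
The binomial coefficient is equivalent to $2\sqrt{l/\pi}$ and $l\sim\sigma\Theta/\pi$. This proves \eqref{three}.

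Set $\widetilde Z_+\triangleq Z_+/\gamma$. On $\Gamma$, the system \eqref{ZS} becomes
$$\partial_\theta\widetilde Z_+=\frac{\ii g}{2\sigma}\big(\widetilde Z_+-\chi Z_-\big),\qquad\partial_\theta Z_-=\frac{\ii g}{2\sigma}\big(\chi^{-1}\widetilde Z_+-Z_-\big).$$
Its coefficients are $O(\sigma^{-1/2})$ in $L^1(\Gamma)$. Rescale $\psi$ so that the value $(z_+,z_-)$ of $(\widetilde Z_+,Z_-)$ at the left end of $\Gamma$ satisfies $|z_+|+|z_-|=1$. By Gronwall's lemma,
$$(\widetilde Z_+,Z_-)=(z_+,z_-)+O(\sigma^{-1/2})\qquad\textnormal{on }\Gamma.$$
The periodicity of $\widetilde Z_+$ means that $\int_\Gamma g\widetilde Z_+=\int_\Gamma g\chi Z_-$, that is,
$$Lz_+=z_-\int_\Gamma g\chi\,d\theta+O(1).$$
By \eqref{three}, $z_-=O(\sigma^{-1/2})$, hence $|z_+|\geqslant\frac12$. Since $\mathtt w\geqslant c>0$ on the real axis,
$$\gamma^{-1}T_+\Lambda=\int_\Gamma\widetilde Z_+\mathtt w\,d\theta=z_+\int_0^\Theta\mathtt w\,d\theta+O(\sigma^{-1/2})\neq0.$$
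This proves $(R3)$.

\smallskip\noindent$\blacktriangleright$ \textbf{Size of the clusters:} Let $\sigma_0$ be a large constant. Divide the eigenvalues with $|\im z|\geqslant\sigma_0$ into four families, according to their type and to the sign of $\im z$. Let $\mu>\mu'$ be the imaginary parts of two members of one family, with $\mu-\mu'\geqslant\sigma_0$. Since $\re z$ is bounded on $\Sigma$, both $\mu$ and $\mu'$ satisfy \eqref{type}. With $\underline\mu\triangleq\min(|\mu|,|\mu'|)$, we have
$$\frac{L\sigma_0}{4\underline\mu^2}\leqslant D\triangleq\frac L2\Big(\frac1{\mu'}-\frac1\mu\Big)\leqslant\frac L{2\sigma_0}.$$
For $j\geqslant1$, put $\Delta\triangleq\mu-\mu'-j\sigma_*$. According to the type, \eqref{type}, $(R1)$ and \eqref{tune} give, modulo $2\pi$,
$$T_+\Delta\equiv-D+O(\underline\mu^{-2})\qquad\textnormal{or}\qquad T_-\Delta\equiv D+j\alpha+O(\underline\mu^{-2}).$$
The numbers $D$ and $j\alpha$ are both positive. So we can fix $\sigma_0$, depending only on $I$, such that
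\begin{equation}\label{sep}
|\Delta|\geqslant c\,\underline\mu^{-2}\qquad\textnormal{whenever }j\alpha\leqslant1.
\end{equation}
Let $d_1$ bound the number of eigenvalues with $|\im z|<\sigma_0$, uniformly on $I$, and set $d\triangleq d_1+4d_0$. Take $n$ so large that $dM\alpha\leqslant1$ and $\sigma_*\geqslant2\sigma_0$.

Suppose that a cluster meeting $\{|z|\leqslant K\}$ has more than $d$ eigenvalues. Adding one link at a time, we find a connected subset meeting this disc, with at most $d+1$ points and total multiplicity larger than $d$. For $K$ large, it lies in $\{|z|\leqslant2K\}$. Any two of its points satisfy $|z-z'-\ii j\sigma_*|\leqslant dK^{-3}$ for some $|j|\leqslant dM$. If they are in the same family, \eqref{sep} forces $j=0$. By Lemma \ref{lem spec}-(i), each family then contributes at most $d_0$ eigenvalues, a contradiction. This proves $(R4)$.
\end{proof}

\section{Dynamics near a resonant state}\label{sec dyn}
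We now fix $M$ and a state given by Proposition \ref{prop res}, and we let an amplitude $\eps$ tend to $0$. From here on, constants may depend on $M$ and on this state, but not on $\eps$ or $t$. We construct a time periodic approximate solution and prepare the estimates for its perturbations. Set
$$\lambda\triangleq\eps\sigma_*|\Lambda|.$$

\subsection{An approximate solution with an attracting characteristic}
The antilinear involution $\mathcal Sr(x)\triangleq\overline{r(-x)}$ anticommutes with $\cL$. We can therefore normalize $\psi$ by $\mathcal S\psi=\psi$.

\begin{lem}\label{lem app}
There exist $\omega=\sigma_*+O(\eps^2)$, polynomial in $\eps$, and a smooth real pair
$$U(t,x)=\cu(x)+\sum_{n=1}^M\eps^nU_n(\omega t,x),\qquad U_1(\varphi,\cdot)=\re(e^{\ii\varphi}\psi),$$
with the following properties. Each $U_n$ is a trigonometric polynomial in $\varphi$ of degree at most $n$, whose two components have the same mean in $x$, independent of $\varphi$. For $r=U-\cu$, the residual $\mathcal R\triangleq\partial_tr-\cL r+\frac12\partial_x(r^2)$ has zero mean and is $O(\eps^{M+1})$ in $C^1$.
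\end{lem}
\begin{proof}
Write $\omega=\sigma_*+\sum_{n=1}^{M-1}\eps^n\omega_n$ and impose $U_n(-\varphi,-x)=U_n(\varphi,x)$. At order $n\geqslant2$, \eqref{pert} reads
$$(\sigma_*\partial_\varphi-\cL)U_n+\omega_{n-1}\partial_\varphi U_1=F_n.$$
Here $F_n$ is determined by the previous steps. It is real, odd in $(\varphi,x)$, of zero mean in $x$ and of degree at most $n$ in $\varphi$. We solve for each harmonic $e^{\ii j\varphi}$, $j\geqslant0$, and take conjugates for $j<0$.

For $j=0$, use Lemma \ref{lem spec}-(iii). For $2\leqslant j\leqslant n$, the operator $\ii j\sigma_*-\cL$ is invertible by $(R2)$. For $j=1$, simplicity gives a unique $\omega_{n-1}\in\mathbb C$ and a unique solution in the spectral complement of $\psi$. Applying $\mathcal S$ and using uniqueness, we see that $\omega_{n-1}$ is real and that $U_n$ has the required parity. Finally $\omega_1=0$, because $F_2$ has only even harmonics.
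\end{proof}

Let $D_\pm\triangleq\partial_t+U_\pm\partial_x$. The next lemma provides a phase $\phi$ which locates the attracting characteristic, and weights which remove the oscillations of $\partial_xU_\pm$.

\begin{lem}\label{lem weights}
There exist smooth functions $\phi(t,x)\in\R/2\pi\Z$ and $m_\pm(t,x)=\cu_\pm+O(\eps)$, with bounded derivatives, such that $\phi(0,x_0)=0$ for some $x_0$ and
\begin{align}
D_+\phi&=-\lambda\sin\phi+O(\eps^2),\label{phase}\\
D_+\log m_+&=\partial_xU_++\lambda\cos\phi+O(\eps^2),\qquad D_-\log m_-=\partial_xU_-+O(\eps^2).\label{weights}
\end{align}
\end{lem}
\begin{proof}
By $(R1)$, the angle $\vartheta\triangleq\omega t-\sigma_*\tau_+(x)$ is well-defined on $\R\times\T_L$. With $Z_+=\cu_+\psi_+e^{\ii\sigma_*\tau_+}$,
$$D_+\vartheta=-\eps\sigma_*\re\big(e^{\ii\vartheta}Z_+\cu_+^{-2}\big)+O(\eps^2).$$
By the definition of $\Lambda$, the equation $\cu_+\partial_xq_+=Z_+\cu_+^{-2}-\Lambda$ has a periodic solution. Then
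$$\phi\triangleq\vartheta+\eps\sigma_*\re(e^{\ii\vartheta}q_+)+\arg\Lambda+\tfrac\pi2$$
satisfies \eqref{phase}, with an error $O(\eps^2)$ in $C^1$. The map $\phi(0,\cdot)$ has non-zero degree, so it vanishes somewhere. Differentiating \eqref{phase} in $x$ gives \eqref{weights} for $m_+\triangleq-\sigma_*/\partial_x\phi$.

Since $\sigma_*T_-\notin2\pi\Z$, the equation $(\ii\sigma_*+\cu_-\partial_x)q_-=\cu_-\partial_x(\psi_-/\cu_-)$ has a periodic solution. We take $m_-\triangleq\cu_-\exp\big(\eps\re(e^{\ii\omega t}q_-)\big)$.
\end{proof}

\subsection{Energy inequality}
Let $u=U+w$ be a smooth real solution of \eqref{sys} with $w(0)\in X$. Then $w(t)\in X$ and
\begin{equation}\label{eq w}
\partial_tw=\mathcal A(t)w-\tfrac12\partial_x(w^2)-\mathcal R,\qquad\mathcal A(t)w\triangleq-\partial_x(Uw)+\cK w.
\end{equation}
Given $k\geqslant2$, let $\mathcal B$ be the bilinear form of Lemma \ref{lem sym} and set
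$$\mathcal E(t)\triangleq\sum_\pm\int m_\pm w_\pm^2\,dx+\mathcal B(w,w).$$

\begin{lem}\label{lem energy}
One has $\big|\mathcal E-\|w\|^2\big|\leqslant C\eps\|w\|^2+C\|w\|_{-1}^2$ and
$$\dot{\mathcal E}\leqslant\big(\lambda+C\eps^2+C\|w\|_{L^\infty}\big)\|w\|^2+C\eps\|w\|\|w\|_{-1}+C\|w\|_{-k}^2+C\eps^{M+1}\|w\|.$$
\end{lem}
\begin{proof}
The first claim follows from $m=\cu+O(\eps)$ and the bound on $\mathcal B$. Integrating by parts, with summation over the two components,
\begin{align*}
\dot{\mathcal E}={}&\int(D\log m-\partial_xU)mw^2+\tfrac23\int\partial_xm\,w^3+2\int(m-\cu)w\,\cK w-2\int mw\mathcal R\\
&+2\big(\langle\cK w,w\rangle+\mathcal B(\cL w,w)\big)-2\mathcal B\Big(\partial_x\big((U-\cu)w+\tfrac12w^2\big)+\mathcal R,w\Big).
\end{align*}
It remains to use \eqref{weights}, Lemma \ref{lem sym} and $\|\cK w\|\leqslant C\|w\|_{-1}$.
\end{proof}

\subsection{Control of the low frequencies}
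Lemma \ref{lem energy} is useful only when the negative norms of $w$ are small. We show that they are governed by an almost closed finite dimensional system. This system may be unstable, but it has slowly growing solutions, with a loss that does not depend on $M$.

\begin{lem}\label{lem low}
Let $s\in\N^*$. There exists $k\geqslant2$ such that the following holds for small $\eps$. There are a number $\kappa\in[\frac{11}{10}\lambda,\frac65\lambda]$, a finite dimensional real space $Y\subset X$ of smooth real pairs, and linear maps $\Psi(t)$, from the real pairs of $X^{-1}$ to $Y$, and $B(t):Y\to Y$, both smooth in $t$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\|\Psi w\|\leqslant\eps^{-1/4}\|w\|_{-1}$. For $y\in Y$, $\|\Psi y-y\|\leqslant\frac12\|y\|$ and $\|y\|_{C^s}\leqslant\eps^{-1/4}\|y\|$.
\item $\|(\partial_t\Psi+\Psi\mathcal A-B\Psi)w\|\leqslant\eps^M\|w\|$.
\item $\|w\|_{-k}\leqslant C\|\Psi w\|+C\eps^{3/4}\|w\|$.
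\item For $T\leqslant\eps^{-2}$, there is a linear operator $\mathcal G$ on $C([0,T],Y)$ such that $y=\mathcal G\mathtt f$ solves $\dot y=By+\mathtt f$ and
$$\sup_{[0,T]}e^{-\kappa t}\|y(t)\|\leqslant\eps^{-d-2}\sup_{[0,T]}e^{-\kappa t}\|\mathtt f(t)\|.$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $K\triangleq\eps^{-\nu}$. Below, the finitely many exponents denoted $C$ in $K^C$ depend on $d_0,d,M,s$, but neither on $\nu$ nor on $k$. We fix $\nu>0$ so small that all these powers are at most $\eps^{-1/4}$.

Choose $z_0\notin\Sigma$. For each $i\in\Z$, the map $\cL-z_0:X^{i+1}\to X^i$ is an isomorphism, since it has index zero and its kernel consists of smooth functions. Hence the resolvent bound of Lemma \ref{lem spec} holds on every $X^i$.

\smallskip\noindent$\blacktriangleright$ \textbf{Spectral projections:} There are $O(K)$ clusters $\cC$ meeting $\{|z|\leqslant K\}$. For each of them, let $\Omega$ be its $\frac12K^{-3}$-neighborhood and
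$$\Pi_\cC\triangleq\frac1{2\ii\pi}\oint_{\partial\Omega}(z-\cL)^{-1}dz.$$
The range $X_\cC$ has dimension at most $d$. Inserting the factor $(z-z_0)^{2i}$ in the integral shows that $\Pi_\cC:X^{-i}\to X^i$ has norm at most $K^C$ for $0\leqslant i\leqslant M+s+2$.

The reduced resolvent $R_\cC(z)\triangleq(\cL-z)^{-1}(1-\Pi_\cC)$ is holomorphic outside $\Sigma\setminus\cC$. Its norm is at most $K^C$ when $\dist(z,\Sigma\setminus\cC)\geqslant\frac12K^{-3}$. Indeed, apply the maximum principle on a circle around $z$, of radius at most $\frac14K^{-3}$, which stays at distance $cK^{-3}$ from the at most $d$ points of $\cC$.

\smallskip\noindent$\blacktriangleright$ \textbf{Decoupling of one cluster:} Write $\mathcal A=\cL+\sum_{n=1}^M\eps^n\mathcal A_n(\omega t)$, with $\mathcal A_nw\triangleq-\partial_x(U_nw)$. We look for maps with values in $X_\cC$ of the form
$$\Psi_\cC=\sum_{n=0}^M\eps^n\Psi_n(\omega t),\qquad B_\cC=\cL|_{X_\cC}+\sum_{n=1}^M\eps^nB_n(\omega t),$$
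where $\Psi_0=\Pi_\cC$, $\Psi_n\Pi_\cC=0$ for $n\geqslant1$, and $\Psi_n,B_n$ have degree at most $n$ in $\varphi$. At order $n$, the identity $\partial_t\Psi_\cC+\Psi_\cC\mathcal A=B_\cC\Psi_\cC$ reads
$$\sigma_*\partial_\varphi\Psi_n+\Psi_n\cL-\cL\Psi_n-B_n\Pi_\cC=F_n\triangleq\sum_{i=1}^{n-1}(B_i-\omega_i\partial_\varphi)\Psi_{n-i}-\sum_{i=1}^n\Psi_{n-i}\mathcal A_i.$$
It is solved by $B_n\triangleq-F_n|_{X_\cC}$ and, for the coefficient of $e^{\ii j\varphi}$,
$$\Psi_{n,j}\triangleq\frac1{2\ii\pi}\oint_{\partial\Omega}(z-\cL)^{-1}F_{n,j}\,R_\cC(z-\ii j\sigma_*)\,dz.$$
Indeed, by the definition of a cluster, $z-\ii j\sigma_*$ is at distance at least $\frac12K^{-3}$ from $\Sigma\setminus\cC$ for $z\in\overline\Omega$ and $|j|\leqslant M$. So the last factor is holomorphic in $\Omega$, and Cauchy's theorem gives
$$\Psi_{n,j}(\cL+\ii j\sigma_*)-\cL\Psi_{n,j}=F_{n,j}(1-\Pi_\cC).$$
Each step costs one derivative and a power of $K$. By induction, $B_n$ and $\Psi_n:X^{n-M-1}\to X$ have norm at most $K^C$. The remaining error is at most $\eps^{M+1}K^C$ as an operator on $X$.

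Summing over the clusters, set $\Pi\triangleq\sum\Pi_\cC$, $\Psi\triangleq\sum\Psi_\cC$ and $B\triangleq\sum B_\cC\Pi_\cC$. These operators commute with complex conjugation, which permutes the clusters. Let $Y$ be the set of real elements of the range of $\Pi$. Since $\Psi-\Pi:X^{-1}\to X$ has norm at most $\eps K^C$, we obtain (i) and (ii).

\smallskip\noindent$\blacktriangleright$ \textbf{Negative norms:} The function $(\cL-z)^{-1}(1-\Pi)$ is holomorphic in $\{|z|\leqslant K\}$. Apply Cauchy's formula on a circle of radius in $[K/2,K]$ at distance at least $c$ from $\Sigma$. This gives $\|\cL^{-k}(1-\Pi)\|\leqslant C_kK^{C-k}$, where the inverse is taken on $\ker\Pi$. Since $\cL^k:X\to X^{-k}$ is bounded,
$$\|(1-\Pi)w\|_{-k}\leqslant C_kK^{C-k}\|w\|.$$
Choosing $k$ with $K^{C-k}\leqslant\eps$ proves (iii).

\smallskip\noindent$\blacktriangleright$ \textbf{Slowly growing solutions:} Let $P\triangleq2\pi/\omega$. As $\cL_0$ is skew-adjoint, $|\re\langle B_\cC y,y\rangle|\leqslant C\|y\|^2$ on $X_\cC$. The propagator of $B_\cC$ is thus bounded over times at most $P$, uniformly in $\cC$ and $\eps$. Let $\mathcal M_\cC$ be its value over $[0,P]$.

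These matrices have $O(K)$ eigenvalues in total. We can therefore pick $\kappa\in[\frac{11}{10}\lambda,\frac65\lambda]$ such that the circle $|z|=e^{\kappa P}$ is at distance at least $c\eps/K$ from all of them. By Cramer's rule in an orthonormal basis of $X_\cC$,
$$\|(z-\mathcal M_\cC)^{-1}\|\leqslant C(K/\eps)^d\qquad\textnormal{for }|z|=e^{\kappa P}.$$
Suppose that $\|\mathtt f(t)\|\leqslant e^{\kappa t}$, and extend $\mathtt f$ by zero to $\R$. For $y_n\triangleq e^{-\kappa nP}\Pi_\cC y(nP)$, Duhamel's formula turns the equation into
$$e^{\kappa P}y_{n+1}-\mathcal M_\cC y_n=\mathtt f_n.$$
Here $\|\mathtt f_n\|\leqslant K^C$, and only $O(\eps^{-2})$ of the $\mathtt f_n$ are non-zero. By Fourier series, there is a unique solution in $\ell^2(\Z)$, and its norm is at most $K^C\eps^{-d-1}$. Solving the equation between the times $nP$ and summing over the clusters defines $\mathcal G$. It preserves reality by uniqueness, and satisfies (iv).
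\end{proof}

\section{Formation of the folds}
We now combine the previous results. We first treat the resonant states and then conclude by density.

\begin{prop}\label{prop blow}
For every arc $I$ as above and every $s\in\N^*$, there exist a state $\cu$ on this arc and $C>0$ with the following property. For every small $\eps>0$, there is a smooth solution of \eqref{sys} with $\|u(0)-\cu\|_{C^s}\leqslant C\eps$ whose lifespan is at most $C\eps^{-1}|\log\eps|$.
\end{prop}
\begin{proof}
Let $d$ be given by Proposition \ref{prop res}, and set
$$N\triangleq5(d+s+7),\qquad M\triangleq2N.$$
Take the resonant state associated with this $M$ and the objects of Section \ref{sec dyn}. Define
$$T\triangleq\frac{2N}{3\lambda}|\log\eps|,\qquad\mu(t)\triangleq\eps^Ne^{\kappa t}.$$
Since $\kappa\leqslant\frac65\lambda$,
\begin{equation}\label{mu}
\eps^N\leqslant\mu(t)\leqslant\eps^{N/5}\leqslant\eps^{d+8}\qquad\textnormal{on }[0,T].
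\end{equation}

\noindent$\blacktriangleright$ \textbf{A family of data:} Choose $\mathtt k\in\frac{2\pi}L\N\cap[\eps^{-5},2\eps^{-5}]$ and consider the ripple
$$w^\sharp\triangleq\big(-\eps^{N+2}\sin(\mathtt k(x-x_0))\,,\,0\big).$$
Let $\mathbb B$ be the closed ball of radius $\eps^{N+1}$ in $Y$. By Lemma \ref{lem low}-(i), for each $\xi\in\mathbb B$ there is a unique $y_\xi\in Y$ with $\Psi(0)(w^\sharp+y_\xi)=\xi$, and $\|y_\xi\|_{C^s}\leqslant C\eps^{N+3/4}$. Let $u=U+w$ be the solution with $w(0)=w^\sharp+y_\xi$. Then
\begin{equation}\label{init}
\|w(0)\|_{C^s}\leqslant\eps,\qquad\|w(0)\|_{L^\infty}=o(\eps^N),\qquad\partial_xw_+(0,x_0)\leqslant-\tfrac12\eps^{N-3}.
\end{equation}
It suffices to show that one of these solutions has lifespan at most $T$. Assume on the contrary that all of them are smooth on $[0,T]$. They then depend continuously on $\xi$ in $C([0,T],H^2)$.

\smallskip\noindent$\blacktriangleright$ \textbf{Choice of the parameter:} By \eqref{eq w}, $y\triangleq\Psi w$ solves $\dot y=By+\mathtt f_\xi$ and $y(0)=\xi$, where
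$$\mathtt f_\xi\triangleq(\partial_t\Psi+\Psi\mathcal A-B\Psi)w-\Psi\big(\tfrac12\partial_x(w^2)+\mathcal R\big).$$
Let $\widetilde{\mathtt f}_\xi(t)$ be the radial retraction of $\mathtt f_\xi(t)$ onto the closed ball of radius $\eps^{d+3}\mu(t)$ in $Y$. By Lemma \ref{lem low}-(iv),
\begin{equation}\label{green}
\|\mathcal G\widetilde{\mathtt f}_\xi(t)\|\leqslant\eps\mu(t).
\end{equation}
So $\xi\mapsto\mathcal G\widetilde{\mathtt f}_\xi(0)$ maps $\mathbb B$ continuously into itself. By Brouwer's theorem it has a fixed point $\xi$, which we keep from now on.

\smallskip\noindent$\blacktriangleright$ \textbf{The height stays small:} We claim that on $[0,T]$
\begin{equation}\label{boot}
\|w(t)\|\leqslant\mu(t),\qquad\|w(t)\|_{L^\infty}\leqslant\eps^{-2}\mu(t).
\end{equation}
Both inequalities are strict at $t=0$. Suppose that they hold on $[0,t_1]$. There, $\|w\|_{L^\infty}\leqslant\eps^{d+6}$ by \eqref{mu}, and Lemma \ref{lem low}-(i)-(ii) gives
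$$\|\mathtt f_\xi\|\leqslant\eps^M\mu+C\eps^{-1/4}\big(\eps^{d+6}\mu+\eps^{M+1}\big)\leqslant\eps^{d+3}\mu.$$
Thus $\mathtt f_\xi=\widetilde{\mathtt f}_\xi$ on $[0,t_1]$. On this interval, $y$ and $\mathcal G\widetilde{\mathtt f}_\xi$ solve the same Cauchy problem, so they coincide. From \eqref{green}, Lemma \ref{lem low}-(iii) and interpolation, we infer
$$\|w\|_{-k}\leqslant C\eps^{3/4}\mu,\qquad\|w\|_{-1}\leqslant C\eps^{3/(4k)}\mu.$$
Lemma \ref{lem energy} now gives $\mathcal E=\|w\|^2+o(\mu^2)$ and $\dot{\mathcal E}\leqslant(1+o(1))\lambda\mu^2$. Integrating and using \eqref{init},
$$\|w(t)\|^2\leqslant\Big(\frac\lambda{2\kappa}+o(1)\Big)\mu(t)^2\leqslant\tfrac12\mu(t)^2.$$
Next, follow the characteristics $\dot x=U_\pm+w_\pm$. Along them, $\dot w_\pm=-\partial_xU_\pm\,w_\pm-e[w]-\mathcal R_\pm$. Since $|w|\leqslant\eps^2$, the identities \eqref{phase}-\eqref{weights} also hold for the derivative along these curves. As $\|e[w]\|_{L^\infty}\leqslant C\|w\|$, we obtain
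$$\frac d{dt}|m_\pm w_\pm|\leqslant\tfrac{21}{20}\lambda\,|m_\pm w_\pm|+C\mu.$$
Because $\kappa\geqslant\frac{11}{10}\lambda$, this yields
\begin{equation}\label{sup}
\|w(t)\|_{L^\infty}\leqslant C\eps^{-1}\mu(t).
\end{equation}
Both bounds in \eqref{boot} have been strictly improved. By continuity, \eqref{boot} and \eqref{sup} hold on $[0,T]$.

\smallskip\noindent$\blacktriangleright$ \textbf{The slope blows up:} Follow the characteristic of $u_+$ issued from $x_0$. Along it, $\phi$ starts at $0$ and solves $\dot\phi=-\lambda\sin\phi+O(\eps^2)$. Hence $|\phi|\leqslant C\eps$ on $[0,T]$. Differentiating \eqref{eq w}, the slope $p\triangleq\partial_xw_+$ satisfies
$$\dot p=-2\partial_xU_+\,p-p^2-\partial_{xx}U_+\,w_++\tfrac12(w_+-w_-)-\partial_x\mathcal R_+.$$
By \eqref{weights} and \eqref{sup}, the quantity $q\triangleq-m_+^2p$ obeys
$$\dot q=\big(2\lambda+O(\eps^2)\big)q+m_+^{-2}q^2+O(\eps^{-1}\mu),\qquad q(0)\geqslant c\,\eps^{N-3}.$$
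As long as $q(t)\geqslant\frac12q(0)e^{\kappa t}$, the last term is $O(\eps^2)q$, and therefore
$$\dot q\geqslant\tfrac95\lambda q+cq^2.$$
Since $\kappa<\frac95\lambda$, this inequality persists on $[0,T]$. At time $\frac56T$ it gives $q\geqslant q(0)\eps^{-N}\geqslant1$. Then $\dot q\geqslant cq^2$ makes $q$ infinite before the time $\frac56T+c^{-1}<T$. This contradicts the smoothness of $u$ on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm main} and \ref{thm EP}]
If the E-state is not flat, we replace $\mathbf m$ by its multiple corresponding to the minimal period. We rescale as in \eqref{sys} and use the symmetries. By Lemma \ref{lem branch}, whether the state is flat or not, each of its $C^s$ neighborhoods contains an arc $I$ of non-flat states with $\ell=L$. By Proposition \ref{prop blow}, the state is thus a limit in $C^s$ of smooth data with finite lifespan.

These data satisfy $\int(u_+-u_-)\,dx=2L$. Their two means therefore differ from those of the state by the same small constant, which we remove by a boost. By Lemma \ref{lem fold}, a high enough Fourier truncation still has a finite lifespan, and it has the same means. This proves Theorem \ref{thm main}. Theorem \ref{thm EP} is the case of $S_{\textnormal{flat}}(-\frac1L,\frac1L)$ with $\mathbf m=1$, combined with Lemma \ref{lem fold}.
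\end{proof}

\appendix
\section{A positive almost conserved energy}
The conserved form \eqref{form} is indefinite. Since the two boundaries have different speeds, we can reverse its sign on one of them, at the cost of a smoothing error. The construction is the classical decoupling of \cite{T75}.

\begin{lem}\label{lem sym}
For every $k\geqslant2$, there is a symmetric bilinear form $\mathcal B$ on the real pairs of $X^{-1}$ such that
$$|\mathcal B(w,w')|\leqslant C\|w\|_{-1}\|w'\|_{-1},\qquad\big|\langle\cK w,w\rangle+\mathcal B(\cL w,w)\big|\leqslant C\|w\|_{-k}^2.$$
\end{lem}
\begin{proof}
We work with matrix pseudo-differential operators on $\T_L$, modulo smoothing operators. In this calculus, the projection on zero mean functions is the identity. The principal symbol of $\cL$ is $-\ii\xi\diag(\cu_+,\cu_-)$, and its off-diagonal part has order $-1$.

Let $\cL'$ be any operator with this principal symbol, whose off-diagonal part $R$ has order $-n\leqslant-1$. Since $\cu_+\neq\cu_-$, dividing the entries of the symbol of $R$ by $\pm\ii\xi(\cu_+-\cu_-)$ gives an off-diagonal operator $P$ of order $-n-1$ such that $P\cL'-\cL'P+R$ has order $-n-1$. The off-diagonal part of $(1+P)\cL'(1+P)^{-1}$ then has order $-n-1$. After finitely many steps we get $\Phi$, with $\Phi-1$ of order $-2$, such that $\Phi\cL\Phi^{-1}$ is diagonal up to order $-2k$.

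Let $S$ be a representative of $\Phi^{-1}\diag(1,-1)\Phi$ acting on $X$. Then $S-\diag(1,-1)$ has order $-2$ and $S\cL-\cL S$ has order $-2k$. Define $\mathcal B$ by
$$\re[Sw,w]=\|w\|^2+\mathcal B(w,w).$$
The first bound follows from \eqref{form}. Differentiate this identity in the direction $\cL w$. Since $\cL$ is skew-symmetric for \eqref{form} and $\cL_0$ is skew-adjoint in $X$,
$$2\langle\cK w,w\rangle+2\mathcal B(\cL w,w)=\re\big[(S\cL-\cL S)w,w\big]=O(\|w\|_{-k}^2).\qedhere$$
\end{proof}

\end{document}
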